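\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ls}{\lesssim}

\title[Collapse of nondegenerate bubbles]{Collapse of nondegenerate bubbles in the harmonic map flow, with and without free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the harmonic map flow from a closed surface into a closed manifold $N$, and the harmonic map flow with free boundary on a closed submanifold $N\subset\R^n$. We prove that every nondegenerate minimal sphere (if $\dim N\ge3$) and every nondegenerate free boundary minimal disc (if $\dim N\geq 2$) is the profile of a finite time singularity. No symmetry is assumed and the Morse index is arbitrary. The bubble collapses at the rate
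\[
\lambda(t)=\sqrt{T-t}\;e^{-(1+o(1))\sqrt{|\log(T-t)|}},
\]
which does not depend on the target. For index zero this happens for an open set of initial data. For embedded nondegenerate bubbles, every other rate is faster by a power of $T-t$. In particular, the map at the singular time need not be H\"older continuous, even when the target is real analytic.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact Riemannian surface, let $N\subset\R^n$ be a closed submanifold, and let $\Pi(p)$ be the orthogonal projection onto $T_pN$. The energy $E(u)=\frac12\int_M|\nabla u|^2$ has two classical gradient flows attached to $N$. If $\partial M=\emptyset$, there is the harmonic map flow
\begin{equation}\tag{I}
u_t=\Pi(u)\Delta u,\qquad u\in N\qquad\text{on }M\times(0,T).
\end{equation}
If $\partial M\ne\emptyset$, there is the harmonic map flow with free boundary
\begin{equation}\tag{B}
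\begin{cases}
u_t=\Delta u&\text{in }M\times(0,T),\\
u\in N,\quad \partial_{\mathbf n}u\perp T_uN&\text{on }\partial M\times(0,T).
\end{cases}
\end{equation}
By Struwe \cite{St85} for (I) and Ma \cite{Ma} for (B), a solution can become singular only by concentrating a \emph{bubble}, that is, a harmonic sphere or a free boundary harmonic disc. Two questions arise. Which bubbles actually concentrate in finite time, and how fast? For (B), the existence of finite time singularities was asked by Chen and Lin \cite[Remark 4.9]{CL}.

Precise answers have been obtained for round targets. For (I) with $N=\mathbb S^2$, blow-up was found by Chang, Ding and Ye \cite{CDY}. Solutions with scale $\lambda\sim(T-t)/|\log(T-t)|^2$ were constructed by Rapha\"el and Schweyer \cite{RS} in the corotational class, and by D\'avila, del Pino and Wei \cite{DPW} without symmetry. For (B) with $N=\mathbb S^1$, Sire, Wei and Zheng \cite{SWZ} constructed solutions with the same rate, and so answered the question of Chen and Lin for the circle. These constructions use the explicit form of the bubble.

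For certain other targets, blow-up has been deduced from the no-neck theorem of Qing and Tian \cite{QT}; see Topping \cite{To} and Chen and Li \cite{CLi}. Topping's target is smooth but not analytic, and his map $u(T)$ is discontinuous. He conjectured that $u(T)$ is continuous for analytic targets. Rupflin, Waldron and Woodward \cite{RWW} recently proved this when a single bubble forms. Waldron \cite{Wa1} showed that $u(T)$ is H\"older continuous if the singularity is \emph{strictly of type II}, meaning $\lambda=O((T-t)^{1/2+\gamma})$ with $\gamma>0$, as in the round examples above.

Here we answer the first question for all nondegenerate bubbles of positive codimension, and we find that they admit a rate very different from that of the round examples. We use one notation for both problems:
\[
\begin{array}{llll}
\text{(I):}& M_0=M,& D=\R^2,& D_0=\R^2,\\
\text{(B):}& M_0=\partial M,& D=\overline{\R^2_+},& D_0=\partial\R^2_+.
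\end{array}
\]
Let $\hat D=D\cup\{\infty\}$ be the round sphere or hemisphere, and let $\hat D_0=D_0\cup\{\infty\}$. Let $G$ be the M\"obius group of $\hat D$ and $G_0\subset G$ its subgroup of rotations.

A bubble is a smooth nonconstant stationary solution $\omega$ on $\hat D$. We call it \emph{nondegenerate} if it is an immersion and all its Jacobi fields are generated by $G$. Its \emph{index} is its Morse index for $E$. Put
\[
S=\omega(\hat D_0)\subset N,\qquad U_{a,\lambda,R}(x)=(\omega\circ R)\Big(\frac{x-a}{\lambda}\Big),\quad a\in D_0,\ \lambda>0,\ R\in G_0 .
\]
A singularity at $(x_*,T)$, with $x_*\in M_0$, is \emph{modelled on $\omega$} if the following holds in conformal coordinates that are isometric at $x_*$. There are continuous $a(t),\lambda(t),R(t)$ such that $\lambda+|a-x_*|=o(\sqrt{T-t})$ and such that $w=u(t)-U_{a,\lambda,R}$ satisfies
\[
\int_{|x-x_*|<3\sqrt{T-t}}\Big(|\nabla w|^2+\frac{\lambda^2|w|^2}{(\lambda^2+|x-a|^2)^2}\Big)dx\to0\quad\text{as }t\nearrow T .
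\]

\begin{theorem}\label{t1}
Let $\omega$ be a nondegenerate bubble and suppose that $\dim N>\dim M_0$. Given a nonempty open subset of $M_0$, there is a smooth $u_0$ whose solution blows up at a finite time $T$ at exactly one point $x_*$, which lies in this subset. The singularity is modelled on $\omega$, we have $E(u(t))\to E(u(T))+E(\omega)$, and
\begin{equation}\label{rate}
\lambda(t)=\sqrt{T-t}\,\exp\Big(-|\log(T-t)|^{1/2}+O\big(|\log(T-t)|^{3/8}\big)\Big).
\end{equation}
There is a point $q_\infty\in S$ such that, as $r\to0$,
\begin{equation}\label{body}
\Big(\fint_{r/2<|x-x_*|<r}|u(x,T)-q_\infty|^2dx\Big)^{1/2}=\exp\Big(-(1+o(1))\sqrt{2|\log r|}\Big).
\end{equation}
In particular $u(T)$ is not H\"older continuous. If $\omega$ has index zero, all of this holds for every smooth initial map in a $C^1$ neighbourhood of $u_0$.
\end{theorem}

The rate \eqref{rate} is the slowest possible one, and it is separated from all others by a gap.

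\begin{theorem}\label{t2}
Let $\omega$ be a nondegenerate bubble that is injective on $\hat D_0$. At any finite time singularity modelled on $\omega$, either \eqref{rate} and \eqref{body} hold, or $\lambda(t)=O((T-t)^{1/2+\gamma})$ for some $\gamma>0$.
\end{theorem}

The first alternative needs a direction in $N$ transverse to $S$. This is why it is not seen for $\mathbb S^1$ and $\mathbb S^2$. Nondegeneracy of minimal spheres is a generic property, so we obtain the following.

\begin{corollary}\label{c1}
Let $N$ be a closed manifold with $\dim N\ge3$ and a generic metric, and let $M$ be any closed surface.
\begin{enumerate}
\item Every immersed minimal two-sphere in $N$ is the profile of a finite time singularity of \textup{(I)} with rate \eqref{rate}.
\item Suppose that $\pi_2(N)\neq0$, and that either $\dim N=3$ or $\pi_1(N)$ has no element of order two. Then a nonempty open set of initial maps blows up in finite time with rate \eqref{rate}.
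\end{enumerate}
\end{corollary}

There are also elementary real analytic examples.

\begin{corollary}\label{c2}
The conclusions of Theorem \ref{t1} hold, for every $M$, in the following cases:
\begin{enumerate}
\item \textup{(B)} with $N$ the spheroid $x_1^2+x_2^2+\kappa x_3^2=1$, where $\kappa>0$ is not an integer;
\item \textup{(B)} with $N$ a standard torus of revolution in $\R^3$;
\item \textup{(I)} with $N=\mathbb S^2\times\mathbb S^1$ and the metric $(2-\cos z)g_{\mathbb S^2}+dz^2$.
\end{enumerate}
In the last two cases they hold for an open set of initial maps.
\end{corollary}

Thus singularities with analytic targets need not be strictly of type II, and the continuity in Topping's conjecture cannot be improved to H\"older continuity. We do not treat degenerate bubbles or bubble trees.

Our proof does not use the inner-outer gluing scheme of \cite{DPW,SWZ}. We attach the bubble, by a short neck, to a point slightly off $S$. The idea that a neck can force blow-up comes from \cite{QT,To,CLi}. The work here is to follow the neck up to the singular time, while its length tends to zero. We use Struwe's monotonicity formula \cite{St88}, a weighted Pohozaev estimate that appears in \cite{Wa2,RWW}, and a sharp description of almost harmonic maps near $\omega$. Rates of the type \eqref{rate} are known for the melting of a disc in the Stefan problem \cite{HV,HR}, which has a similar mechanism.

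Section 2 sets up the problem and Section 3 contains the elliptic estimates. In Section 4 we derive the reduced equations and prove Theorem \ref{t2}. In Section 5 we construct the solutions.

\section{The bubble and its parameters}

\subsection{Setting up the problem}
Let $\vartheta=2\pi$ in case (I) and $\vartheta=\pi$ in case (B), and let $E_*=E(\omega)$. For $a\in D_0$ we write
\[
B_r(a)=\{x\in D:|x-a|<r\},\qquad A_r(a)=B_r(a)\setminus B_{r/2}(a),
\]
and $\partial'B_r(a)=\{x\in D:|x-a|=r\}$. We omit $a$ when $a=0$. The mean of $f$ over $A_r$ is $\bar f_r$. We fix a smooth nonincreasing function $\eta$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Unless stated otherwise, constants depend only on $M,N,\omega$ and on fixed bounds for the energy and the supremum of the maps considered.

A map is \emph{admissible} if it sends $M_0$ (or $D_0$) into $N$. A field $\varphi$ is \emph{tangent along $u$} if $\varphi\in T_uN$ on $M_0$ (or $D_0$). A smooth admissible map has \emph{tension} $\tau$ in a ball if
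\begin{equation}\label{weak}
\int\nabla u\cdot\nabla\varphi=-\int\tau\cdot\varphi
\end{equation}
for all compactly supported $\varphi\in H^1\cap L^\infty$ that are tangent along $u$. In case (B) these $\varphi$ need not vanish on $D_0$. In conformal coordinates with metric $\beta|dx|^2$, both flows read $\tau=\beta u_t$. We use two standard facts.

\smallskip
\noindent\textbf{(F1)} \cite{St85,Ma,St91}. For smooth admissible data there is a unique solution on a maximal interval $[0,T)$. It is bounded, smooth for $t>0$, and continuous in $H^1$ with respect to time and data. It satisfies $\frac{d}{dt}E=-\|u_t\|^2_{L^2}$. There is $\epsilon_0>0$ such that, if $T<\infty$, the solution is smooth up to time $T$ away from finitely many points, at each of which energy at least $\epsilon_0$ concentrates.

\smallskip
\noindent\textbf{(F2)} \cite{DT,JLZ}. Suppose that $u$ has tension $\tau$ in a unit disc or half-disc and that $\|\nabla u\|_{L^2}+\|\tau\|_{L^2}$ is sufficiently small. Then $\|\nabla u\|_{H^1}\ls\|\nabla u\|_{L^2}+\|\tau\|_{L^2}$, with the left side taken on the concentric ball of half the radius.

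\smallskip
Testing \eqref{weak} with radial multiples of $x\cdot\nabla u$ gives the Pohozaev identity
\begin{equation}\label{poh}
\frac r2\int_{\partial'B_r}\big(|u_r|^2-r^{-2}|u_\theta|^2\big)=\int_{B_r}\tau\cdot(x\cdot\nabla u).
\end{equation}
For a solution and a time independent cut-off $\phi$, testing with $\phi^2u_t$ gives
\begin{equation}\label{loc}
\frac{d}{dt}\frac12\int\phi^2|\nabla u|^2+\int\beta\phi^2|u_t|^2=-2\int\phi\,u_t\cdot(\nabla\phi\cdot\nabla u).
\end{equation}

\subsection{The linearized operator}
Let $U=U_{0,\nu,R}$ with $\nu\le\frac12$. Put
\[
p=U(\infty),\quad \ell=\log\frac1\nu,\quad \rho=\frac{\nu}{\nu^2+|y|^2},\quad \|f\|_B^2=\int_B|\nabla f|^2+\rho^2|f|^2 .
\]
We use the same scale invariant norm for other centres and scales. We have $|\nabla U|\simeq\rho$ and $|U-p|\ls\nu/(\nu+|y|)$. Let $\mu$ be the measure on $D_0$ with density $\rho^{\dim D_0}$. For $\nu\le r\le r'\le1$ and $j<\infty$,
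\begin{equation}\label{means}
|\bar f_r-\bar f_{r'}|\ls\Big(1+\log\frac{r'}r\Big)^{1/2}\|\nabla f\|_{L^2(B_{r'})},\qquad
|\bar f_\nu|+\|f\|_{L^j(B_1,\mu)}\ls_j\|f\|_{B_1}.
\end{equation}
The same bounds hold for means over $\partial'B_r$.

Let $\nu\to0$ and $\|f\|_{B_1}=1$ along a sequence. Extend $f$ by inversion and rescale by $\nu$. A subsequence then converges weakly in $H^1(\hat D)$, and strongly in $L^2(\rho^2dy)$ and $L^j(\mu)$. We call the limit the \emph{inner limit} of $f$.

Since $U$ is a bubble,
\begin{equation}\label{force}
\int_D\nabla U\cdot\nabla\psi=\int_{D_0}F\cdot\psi\qquad\text{for all }\psi\in H^1(\hat D),
\end{equation}
where $F=-\Delta U$ in case (I) and $F=\partial_{\mathbf n}U$ in case (B). In both cases $F\perp T_UN$ and $|F|\ls\rho^{\dim D_0}$. Extend $\Pi$ smoothly to $\R^n$, with compact support, and set
\[
Q(f,\varphi)=\int\nabla f\cdot\nabla\varphi+\int_{D_0}F\cdot d\Pi(U)[f]\varphi .
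\]
On fields tangent along $U$, this form is symmetric and is the second variation of $E$. Its kernel consists of the Jacobi fields. Let $k$ be the index. Let $Y_1,\dots,Y_k$ be the negative eigenfunctions of $Q$ along $\omega$, orthonormal in $L^2(\rho^2dy)$. We transport them to $U$ by the rotation and the dilation.

Let $u$ be admissible and $w=u-U$. By Taylor's formula there is a smooth family of bilinear maps $\mathsf B$ on $\R^n\times\R^n$ such that
\begin{equation}\label{normal}
(I-\Pi(U))w=\mathsf B(U,u)[w,w]\qquad\text{on }D_0 .
\end{equation}
Moreover $F\cdot w=\frac12F\cdot d\Pi(U)[w]w+O(|F||w|^3)$ on $D_0$. Integrating by parts and using \eqref{means}, we find
\begin{equation}\label{expand}
E(u;B_1)-E_*=\tfrac12Q(w,w)+O\big(\|w\|_{B_1}^3+\nu\sqrt\ell\,\|w\|_{B_1}+\nu^2\big),
\end{equation}
where $Q$ is integrated over $B_1$.

If $\varphi$ is tangent along $U$, then $\varphi_u=\varphi+(\Pi(u)-\Pi(U))\varphi$ is tangent along $u$. So if $u$ has tension $\tau$, and $\varphi$ is bounded and vanishes on $\partial'B_1$, then \eqref{weak} and \eqref{force} give
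\begin{equation}\label{lin}
\begin{aligned}
Q(w,\varphi)={}&-\int\tau\cdot\varphi_u-\int_{D_0}F\cdot\big(\Pi(u)-\Pi(U)-d\Pi(U)[w]\big)\varphi\\
&-\int\nabla w\cdot\nabla\big((\Pi(u)-\Pi(U))\varphi\big).
\end{aligned}
\end{equation}

\subsection{Choice of the parameters}
Differentiating $U_{a,\lambda,R}$ in its parameters at $a=0$, $\lambda=1$ gives a basis $Z_j^R$ of the Jacobi fields along $\omega\circ R$. Since $\omega$ is an immersion, the matrices $\int Z_i^R\cdot Z_j^R\,\eta(|z|)\,dz$ are uniformly positive definite.

Suppose that $\|u-U_{a,\lambda,R}\|_{B_{2\lambda}(a)}$ is small. By the implicit function theorem there is a locally unique change of the parameters, of comparable relative size, after which $w=u-U_{a,\lambda,R}$ satisfies
\begin{equation}\label{orth}
\int_D w(a+\lambda z)\cdot Z_j^R(z)\,\eta(|z|)\,dz=0\qquad\text{for all }j .
\end{equation}
We then say that $u$ is \emph{modulated}. Along a solution, we differentiate \eqref{orth} in time and invert the matrix above. This gives
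\begin{equation}\label{mod}
|\dot a|+|\dot\lambda|+\lambda|\dot R|\ls\|u_t\|_{L^2(B_\lambda(a))}.
\end{equation}

\subsection{A formal computation}
This subsection is motivation only. Put $s=-\log(T-t)$ and $\nu=\lambda/\sqrt{T-t}$. Suppose that at distance $\sqrt{T-t}$ from the bubble the map is at distance $d$ from $S$. The neck then carries the flux $d/\ell$.

Seen from outside, the bubble is an absorbing hole of radius $\nu$. The first eigenvalue of $-\Delta+\frac y2\cdot\nabla$ outside such a hole is about $1/(2\ell)$, so $d'\approx-d/(2\ell)$. On the other hand, \eqref{poh} suggests that $-\ell\lambda\dot\lambda\simeq(d/\ell)^2$, so $\ell\approx\log(1/d)$. Hence $\ell'\approx1/(2\ell)$, that is, $\ell\approx\sqrt s$.

\section{Linear theory near the bubble}

In this section $u$ is smooth, admissible and modulated by $U=U_{0,\nu,R}$, and $w=u-U$.

\subsection{Coercivity}
Define $b=b(w)\in\R^k$ by $b_j=\int_{B_1}\rho^2\,w\cdot Y_j$.

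\begin{lemma}\label{coer}
There are $\epsilon_1,c_1,C_1,R_0>0$ with the following property. If $\nu\le\epsilon_1$ and $\|w\|_{B_1}\le\epsilon_1$, then
\[
c_1\|w\|_{B_1}^2\le E(u;B_1)-E_*+C_1(\nu^2\ell+\mathcal X),
\]
where $\mathcal X$ is any one of
\[
\nu^{-2}\|w\|^2_{L^2(B_{R_0\nu})},\qquad \nu^2\|\tau\|^2_{L^2(B_1)},\qquad |b|^2 .
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\epsilon_1=c_1=1/j$ and $C_1=R_0=j$. By \eqref{expand}, along this sequence
\[
\nu^2\ell+\mathcal X=o(\|w\|^2_{B_1}),\qquad \limsup Q(w,w)/\|w\|_{B_1}^2\le0 .
\]
Let $W$ be the inner limit of $w/\|w\|_{B_1}$. It is tangent by \eqref{normal}, it satisfies \eqref{orth}, and $Q(W,W)\le0$.

For the first choice of $\mathcal X$ we have $W=0$. For the second, \eqref{lin} with fixed compactly supported test fields shows that $W$ is a Jacobi field, because the point $\infty$ has zero capacity. For the third, $W$ is orthogonal to every $Y_j$, so $Q(W,W)\le0$ again makes it a Jacobi field. By \eqref{orth}, $W=0$ in all cases. But then $Q(w,w)/\|w\|^2_{B_1}\to1$, a contradiction.
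\end{proof}

\subsection{Estimate of the neck}
For the rest of this section we put
\[
\xi=\|w\|_{B_2},\qquad \delta=\|\tau\|_{L^2(B_2)},\qquad H=\|\nabla w\|_{L^2(B_2\setminus B_{1/2})} .
\]
We assume that $\delta\le1$ and that $\nu,\xi\le\epsilon_1$, where $\epsilon_1$ is decreased as needed. The next lemma is a quantitative form of the no-neck theorems of \cite{QT,LW,JLZ}.

\begin{lemma}\label{neck}
We have $\|w\|_{L^\infty(B_1)}\ls\xi^{1/3}$ and
\[
\|w\|_{L^2(A_1)}\ls\xi\,\min\{\ell,\log(1/\xi)\}^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $a_j=\|\nabla u\|_{L^2(A_{2^{-j}})}$. We claim that for some large $J$ and every $j\geq J$,
\begin{equation}\label{three}
\max_{|i-j|\le J}a_i\le\frac1J\quad\Longrightarrow\quad a_j\le\frac12\max_{|i-j|\le J}a_i+J2^{-j/2}.
\end{equation}
Suppose that this fails along a sequence with $J\to\infty$. Rescale $A_{2^{-j}}$ to $A_1$, subtract the value at $(1,0)$, and divide by $a_j$. The rescaled tension has norm at most $2^{-j}=o(a_j^2)$.

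By (F2), a subsequence converges strongly in $H^1_{\rm loc}(D\setminus\{0\})$ to a harmonic function $W$. It satisfies $\|\nabla W\|_{L^2(A_1)}=1$ and $\|\nabla W\|_{L^2(A_{2^i})}\le2$ for all $i\in\mathbb Z$. In case (B), the components of $W$ tangent to $N$ satisfy the Neumann condition and the normal components vanish on $D_0$, so we may reflect. The Laurent expansion now gives $W=W_0+W_1\log|y|$. Passing to the limit in \eqref{poh} gives $W_1=0$, a contradiction. This proves \eqref{three}.

The hypothesis of \eqref{three} holds for $J\le j\le\log_2(1/\nu)-C$. Comparing with the barrier $2^{-\alpha j}+(2^j\nu)^\alpha$, where $\alpha=1/(2J)$, we get
\[
\|\nabla w\|_{L^2(A_r)}\ls r^\alpha+(\nu/r)^\alpha\qquad(\nu\le r\le1).
\]
We sum over dyadic $r$. For the first and last $C\log(1/\xi)$ annuli we use the Cauchy--Schwarz inequality, and for the others the bound just proved. This gives $|\bar w_r|\ls\xi\sqrt{\log(1/\xi)}$ for $\nu\le r\le1$. Together with \eqref{means}, this proves the second assertion.

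By (F2), applied on small balls, $w$ is bounded in $H^2$ on each rescaled annulus $A_r$ and on the rescaled ball $B_\nu$. The inequality $\|w\|_{L^\infty}\ls\|w\|_{L^2}^{1/2}\|w\|_{H^2}^{1/2}$ gives the first assertion.
\end{proof}

\subsection{Decomposition of the error}
Let $\chi=\ell^{-1}\log_+(|y|/\nu)$. Then
\begin{equation}\label{chi}
\int_{B_1}\nabla\chi\cdot\nabla f=\frac\vartheta\ell\Big(\fint_{\partial'B_1}f-\fint_{\partial'B_\nu}f\Big),\qquad \int_{B_1}|\nabla\chi|^2=\frac\vartheta\ell .
\end{equation}
Put $\sigma=(\xi^{1/6}+\nu^{1/4})\xi$.

\begin{prop}\label{dec}
There are a vector $c\in T_pN$ and a harmonic function $h$ such that $w=c\chi+h+e$ in $B_1$, where
\begin{gather}
\|w-c\|_{L^2(A_1)}+\|w-c\|_{L^2(\partial'B_1)}+\|h\|_{B_1}+\sup_{r\le1}\frac{\|\nabla h\|_{L^2(B_r)}}r\ls H+\sigma,\label{d1}\\
\|e\|_{B_1}\ls\delta+|c|/\ell+\sigma .\label{d2}
\end{gather}
For every unit vector $V\in d(\omega\circ R)(T_\infty\hat D_0)$,
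\begin{equation}\label{d3}
|c\cdot V|\ls\delta+\xi+\ell\xi^{4/3}.
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1. Definition of $c$ and $h$.} By \eqref{normal}, the field $\hat w=w-\mathsf B(U,u)[w,w]$ is tangent along $U$. By Lemma \ref{neck}, $\|w-\hat w\|_{B_1}\ls\xi^{4/3}$. Hence \eqref{lin} gives
\begin{equation}\label{lin2}
|Q(\hat w,\varphi)|\ls\delta\|\varphi\|_{L^2}+\xi^{4/3}\|\varphi\|_{B_1}+\xi^2\|\varphi\|_{L^\infty}
\end{equation}
for all $\varphi$ that are tangent along $U$ and vanish on $\partial'B_1$.

On $D_0$, the matrix $P=I+\Pi(U)-\Pi(p)$ maps $T_pN$ into $T_UN$. On $\overline{A_1}$ it is invertible, so $P^{-1}\hat w\in T_pN$ on $\overline{A_1}\cap D_0$. Let $c+h$, with $h(0)=0$, be the harmonic extension of the trace of $P^{-1}\hat w$ on $\partial'B_1$. In case (B) we first reflect the components in $T_pN$ evenly and the others oddly.

Then $c\in T_pN$, and $h\in T_pN$ on $D_0$. The maximum principle gives $|c|+|h|\ls\xi^{1/3}$. We also have $\|\nabla(P^{-1}\hat w)\|_{L^2(A_1)}\ls H+\sigma$, and $|w-P^{-1}\hat w|\ls|w|^2+\nu|w|$ on $A_1$. These bounds, Lemma \ref{neck}, the Poincar\'e inequality and the subharmonicity of $|\nabla h|^2$ give \eqref{d1}.

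\textbf{Step 2. The remainder.} Put $g=c\chi+h$ and $\tilde w=\hat w-Pg$. Then $\tilde w$ is tangent along $U$, vanishes on $\partial'B_1$, and satisfies $|\tilde w|\ls\xi^{1/3}$. Since $|h(y)|\ls\xi|y|$ in $B_{1/2}$, direct integration gives
\[
\|(P-I)g\|_{B_1}+\|g\|_{L^2(B_1,\mu)}\ls|c|/\ell+\sigma .
\]
So it suffices to prove \eqref{d2} for $\tilde w$ in place of $e$.

Let $\varphi$ be as in \eqref{lin2}. By \eqref{chi}, $|\int\nabla(c\chi)\cdot\nabla\varphi|\ls|c|\ell^{-1}\|\varphi\|_{B_1}$. The field $\varphi-(P-I)\varphi$ lies in $T_pN$ on $D_0$, so its gradient is orthogonal to $\nabla h$. Therefore
\[
\Big|\int\nabla h\cdot\nabla\varphi\Big|\ls\int|\nabla h|\Big(\frac{\nu|\nabla\varphi|}{\nu+|y|}+\rho|\varphi|\Big)\ls\nu^{1/4}\xi\|\varphi\|_{B_1}.
\]
For the last inequality, split the integral at $|y|=\sqrt\nu$ and use $\int\rho^2|\varphi|^4\ls\|\varphi\|_{B_1}^4$. Altogether,
\begin{equation}\label{lin3}
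|Q(\tilde w,\varphi)|\ls(\delta+|c|/\ell+\sigma)\|\varphi\|_{B_1}+\xi^2\|\varphi\|_{L^\infty}.
\end{equation}

Suppose that $\delta+|c|/\ell+\sigma=o(\|\tilde w\|_{B_1})$ along a sequence with $\nu,\xi\to0$. By \eqref{lin3}, the inner limit of $\tilde w/\|\tilde w\|_{B_1}$ is a Jacobi field. It satisfies \eqref{orth}, because $\chi=0$ on $B_\nu$. So it vanishes, and $Q(\tilde w,\tilde w)/\|\tilde w\|_{B_1}^2\to1$. But $\xi^2\|\tilde w\|_{L^\infty}\ls\xi^{7/3}\le\sigma^2$, so \eqref{lin3} with $\varphi=\tilde w$ shows that this quotient tends to $0$. This contradiction proves \eqref{d2}.

\textbf{Step 3. The component along $S$.} The group $G$ provides a Jacobi field $Z$ along $U$ with $|Z-V|\ls\nu/(\nu+|y|)$ and $|\nabla Z|\ls\rho$. Since $Q((1-\chi)\hat w,Z)=0$,
\[
Q(\hat w,(1-\chi)Z)=\int_{B_1}\hat w\cdot(\nabla\chi\cdot\nabla Z)-Z\cdot(\nabla\chi\cdot\nabla\hat w).
\]
By \eqref{means}, \eqref{chi} and \eqref{d1}, the right side equals $-\vartheta\,c\cdot V/\ell+O(\xi/\ell)$. Since $\|1-\chi\|_{L^2(B_1)}\ls1/\ell$, the left side is $O(\delta/\ell+\xi^{4/3})$ by \eqref{lin2}. This gives \eqref{d3}.
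\end{proof}

We have $\xi\ls\|w\|_{B_1}+H$ and $\|\chi\|_{B_1}\ls\ell^{-1/2}$. After absorbing $\sigma$, Proposition \ref{dec} and Lemma \ref{neck} give
\begin{equation}\label{size}
\xi\ls\frac{|c|}{\sqrt\ell}+\delta+H,\qquad |c|\ls\xi\min\{\ell,\log(1/\xi)\}^{1/2}.
\end{equation}
Fix a large constant $C_2$. We call the neck \emph{short} if $\ell\le C_2\log(1/\xi)$, and \emph{long} otherwise. For a long neck, \eqref{size} gives $\xi\ls\delta+H$. For a short neck, $\sigma\ls\xi/\ell$ and $\ell\xi^{1/3}\ls1$. In both cases
\begin{equation}\label{sig}
\sigma+\|w-c\chi\|_{B_1}\ls|c|/\ell+\delta+H .
\end{equation}

\subsection{A lower bound for the scale}
A neck with flux $|c|/\ell$ cannot be almost harmonic if the bubble is much smaller than this flux.

\begin{lemma}\label{low}
For every $\Lambda$ there is $\ell_0$ with the following property. Put $m=|c|/\ell$. If $\ell\ge\ell_0$, $\delta\le\Lambda m$ and $\xi\le\min\{\Lambda m\sqrt\ell,\ell^{-3}\}$, then $\nu\ge m\ell^{-2/3}$.
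\end{lemma}

\begin{proof}
Constants here depend on $\Lambda$. Suppose that $\nu<m\ell^{-2/3}$, and let $\Omega=\{y\in D:\ell^{-2/3}<|y|<\ell^{-3/5}\}$. The hypotheses give $\sigma\ls m$. By Proposition \ref{dec},
\[
\|\nabla u-c\nabla\chi\|_{L^2(\Omega)}\ls\nu\ell^{2/3}+\ell^{-3/5}\xi+m\ls m .
\]
On the other hand, $\|c\nabla\chi\|_{L^2(\Omega)}^2=\frac\vartheta{15}m^2\log\ell$. So for large $\ell$,
\[
\int_\Omega|u_r|^2-r^{-2}|u_\theta|^2\gtrsim m^2\log\ell .
\]
By \eqref{poh}, the same integral is at most
\[
C\log\ell\cdot\delta\big(\nu\sqrt\ell+\ell^{-3/5}\xi\big)\ls m^2\ell^{-1/10}\log\ell .
\]
This is impossible for large $\ell$.
\end{proof}

\section{The reduced equations}

\subsection{Self-similar variables}
Let $u$ be a solution on $[0,T)$, and take conformal coordinates with $x_*=0$ and $\beta(0)=1$. Put
\[
s=-\log(T-t),\quad y=e^{s/2}x,\quad v(y,s)=u(x,t),\quad \nu=e^{s/2}\lambda,\quad \alpha=e^{s/2}a .
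\]
Primes denote derivatives in $s$. We assume that $u$ is modulated for $s\ge s_0$, that $a,\lambda\to0$ as $t\to T$, and that
\begin{equation}\label{hyp}
s_0^{-1}+\nu+|\alpha|+\|w\|_{B_2(\alpha)}\le\epsilon_2\qquad(s\ge s_0)
\end{equation}
for a small constant $\epsilon_2$. The notation of Section 3 now refers to $v(\cdot,s)$, with centre $\alpha$.

Let $\Gamma=e^{-|y|^2/4}\eta(|y|/s)^2$, and let $\|\cdot\|_\Gamma$ be the norm of $L^2(\Gamma dy)$. Note that $\int\Gamma=2\vartheta+O(e^{-s})$. Define
\[
\Phi=\frac12\|\nabla v\|_\Gamma^2,\qquad q=\frac{\int\Gamma v}{\int\Gamma},\qquad \cT=\big(\|v_s\|_\Gamma^2+e^{-s/4}\big)^{1/2},\qquad \cD(s)=\int_s^\infty\cT^2 .
\]
The map $v$ has tension $\beta(v_s+\frac y2\cdot\nabla v)$, and $|\beta-1|\ls se^{-s/2}$ on the support of $\Gamma$. So for $\varphi$ tangent along $v$,
\begin{equation}\label{ss}
\int\Gamma(\nabla v\cdot\nabla\varphi+v_s\cdot\varphi)=O\big(e^{-s/4}\cT\|\varphi\|_\Gamma\big).
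\end{equation}
The choice $\varphi=v_s$ gives the monotonicity formula. It shows that $\cD<\infty$ and that
\[
\Phi(s)-\Phi(\infty)=\cD(s)+O(e^{-s/4}).
\]
For $\varphi=y\cdot\nabla v$ we have
\[
\int\Gamma\nabla v\cdot\nabla\varphi=-\frac12\int(y\cdot\nabla\Gamma)|\nabla v|^2\ge\frac14\big\||y|\nabla v\big\|_\Gamma^2 .
\]
Hence $\||y|\nabla v\|_\Gamma\ls\cT$, as in \cite{Wa2,RWW}. Next we use Hardy's inequality in $B_2$ and the Gaussian Poincar\'e inequality. We also use that $B_\nu(\alpha)$ carries a definite amount of energy. This gives
\begin{equation}\label{basic}
\big\||y|\nabla v\big\|_\Gamma+\|v-q\|_\Gamma+|q'|+\nu+|\alpha|+\delta+H\ls\cT .
\end{equation}
By \eqref{mod}, $|\lambda'|+|a'|\ls e^{-s/2}\cT$. Integrating up to $s=\infty$, we obtain
\begin{equation}\label{par}
\nu+|\alpha|\ls\sqrt\cD,\qquad |\ell'|\ls1+\cT/\nu .
\end{equation}

\begin{lemma}\label{en}
We have $\Phi(\infty)=E_*$. At times when $\cT\le\epsilon_2$,
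\begin{equation}\label{est}
\frac{|c|}\ell+\|w-c\chi\|_{B_1(\alpha)}+|q-p-c|\ls\cT,\qquad \cD=\frac\vartheta2\frac{|c|^2}\ell+O(\cT^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $\cT\le\epsilon_2$. All balls are centred at $\alpha$. For $r\ge2\epsilon_2$, \eqref{basic} gives $\|\nabla w\|_{L^2(B_1\setminus B_r)}\ls\cT/r$. By \eqref{sig},
\[
\frac{|c|}\ell\sqrt{\vartheta\log(1/r)}\le C\frac{\cT}{r}+C\frac{|c|}\ell .
\]
Fixing $r$ small, we get $|c|/\ell\ls\cT$. The rest of the first estimate follows from \eqref{sig}, \eqref{d1} and \eqref{basic}.

By \eqref{basic}, $\Phi=E(v;B_1)+O(\cT^2)$ and $E(U;B_1)=E_*+O(\cT^2)$. By \eqref{chi}, \eqref{d1} and the first estimate,
\[
\|\nabla w\|^2_{L^2(B_1)}=\vartheta|c|^2/\ell+O(\cT^2).
\]
The cross term is
\[
\int_{B_1}\nabla U\cdot\nabla w=\int_{D_0\cap B_1}F\cdot w+\int_{\partial'B_1}U_r\cdot(w-c)+\int_{D_0\setminus B_1}F\cdot c ,
\]
where we used $\int_{D_0}F=0$. The first term is $O(\|w\|^2_{L^2(\mu)})=O(\cT^2)$ by \eqref{normal}. The second is $O(\nu\cT)$ by \eqref{d1}. The third is $O(\nu^2)$, because $c\in T_pN$ implies $|F\cdot c|\ls|F||U-p|$. Thus
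\[
\Phi-E_*=\frac\vartheta2\frac{|c|^2}\ell+O(\cT^2).
\]
Along a sequence of times we have $\cT\to0$, and then $\ell\to\infty$. Hence $\Phi(\infty)=E_*$, and the second estimate follows.
\end{proof}

From now on we also assume that $\cD(s_0)\le\epsilon_2^2$. Then
\begin{equation}\label{loj}
\cT^2\gtrsim\cD/\log(1/\cD).
\end{equation}
Indeed, if $\cT>\epsilon_2$ or $\xi\ls\cT$, then $\cD\ls\cT^2$ by \eqref{size} and \eqref{est}. Otherwise the neck is short and $\ell\ls\log(1/\cT)$, so $\cD\ls\ell\cT^2\ls\cT^2\log(1/\cT)$. For (I) with analytic $N$, \eqref{loj} is a case of the weighted \L ojasiewicz inequality of \cite{RWW}.

Since $\cD'=-\cT^2$ and $|q'|\ls\cT$, inequality \eqref{loj} shows that $q$ has a limit $q_\infty$, with
\begin{equation}\label{length}
|q-q_\infty|\ls\sqrt{\cD\log(1/\cD)} .
\end{equation}
Along a sequence with $\cT\to0$ we have $c\to0$, by \eqref{size}. So $q_\infty\in S$.

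\subsection{The two regimes}
Call $p_0\in S$ \emph{regular} if all local sheets of the immersion $\omega|_{\hat D_0}$ through $p_0$ coincide near $p_0$. A point with the least number of preimages is regular, because each nearby point of $S$ must lie on every sheet.

We now assume that $|q(s_0)-p_0|\le\epsilon_2$ for a regular point $p_0$, and we allow constants to depend on $p_0$. By \eqref{length}, $q$ stays in a neighbourhood of $p_0$ in which $S$ is a submanifold. Let $\pi_S$ be the nearest point projection onto $S$, and put
\[
d=\dist(q,S),\qquad L=\log(1/d).
\]
Suppose that $\cT\le\epsilon_2$ and that the neck is short. Split $c=c^\top+c^\perp$ with respect to $T_pS$. By \eqref{d3} and \eqref{size}, $|c^\top|\ls\cT+|c|/\sqrt\ell$. Hence
\[
|c|-|c^\perp|\le\min\{|c^\top|,|c^\top|^2/|c|\}\ls\cT .
\]
Also $|c|^2\ls|c|/\ell\ls\cT$. So \eqref{est} gives
\begin{equation}\label{short}
q-\pi_S(q)=c^\perp+O(\cT),\qquad |c|=d+O(\cT),\qquad \cD=\frac\vartheta2\frac{d^2}\ell+O(\cT^2).
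\end{equation}
In all other cases $\cD\ls\cT^2$. If $\cT\le d$, then $\ell\ge L-C$ by \eqref{basic}. Consequently, at all times,
\begin{equation}\label{key}
\cD\le C_3\Big(\frac{d^2}L+\cT^2\Big).
\end{equation}

\begin{prop}\label{main}
Let $\Lambda\ge2C_3$. Suppose that at some time $s_1\geq s_0$ we have $\cD\le\Lambda d^2/L$, and that $\cD(s_1)$ is sufficiently small in terms of $\Lambda$. Then \eqref{rate} and \eqref{body} hold.
\end{prop}

\begin{proof}
\textbf{Step 1. The hypothesis persists.} By \eqref{length}, $L$ is as large as we wish on $[s_1,\infty)$. Put $X=\cD L/d^2$ and $Y=\cT\sqrt L/d$. Since $|L'|\ls\cT/d$,
\[
X'\le-Y^2+CXY/\sqrt L .
\]
If $X=\Lambda$, then $Y\ge1$ by \eqref{key}, and so $X'<0$. Hence $X\le\Lambda$ on $[s_1,\infty)$. In particular $d>0$, because $\cD>0$.

In the rest of the proof $s$ is large, and constants may depend on $\Lambda$. Together with \eqref{length}, the bound $X\le\Lambda$ gives
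\begin{equation}\label{slow}
\cD\simeq\frac{d^2}L,\qquad |q-q_\infty|\simeq d,\qquad \sup_{[s,s+1]}|d-d(s)|\ls\sqrt{\cD(s)}=o(d(s)).
\end{equation}
Put $m=d/L$. Call $s$ \emph{good} if $\cT\le\gamma d/\sqrt L$, where $\gamma$ is a small constant. At a good time the bound $\cD\ls\cT^2$ fails, so the neck is short. By \eqref{short}, \eqref{slow} and \eqref{size},
\begin{equation}\label{good}
\ell\simeq L,\qquad |c|\simeq d,\qquad \xi\ls d/\sqrt L\qquad\text{at good times}.
\end{equation}
By \eqref{est}, $m\ls\cT$ at good times. At the other times this is trivial. By \eqref{par}, $\ell\ge L-C$ at all times.

\textbf{Step 2. A lower bound for $\nu\cT$.} We claim that
\begin{equation}\label{claim}
\nu\cT\gtrsim m^2L^{-2/3}\quad\text{if $s$ is good, or if }L+2\log L\le\ell\le L+L^{4/5}.
\end{equation}
We may assume that $\nu\cT\le m^2$. All balls are centred at $\alpha$. We first show that, for a small fixed $r_0$,
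\begin{equation}\label{r0}
\|w\|_{B_{r_0}}\ls d/\sqrt L,\qquad |\bar w_{r_0}|\simeq d .
\end{equation}
At good times this follows from \eqref{good} and \eqref{d1}.

In the other case we have $\nu^2\ell+\nu^2\cT^2+|\alpha|^2\ls d^2/L$. Moreover,
\[
E(v;B_{r_0})\le\frac12\int_{B_{r_0}}\Gamma|\nabla v|^2+C\big(|\alpha|^2+\nu^2\ell+r_0^2\|w\|^2_{B_{r_0}}\big).
\]
We apply Lemma \ref{coer} on $B_{r_0}$, with the second choice of $\mathcal X$. For small $r_0$ it gives
\[
\frac{c_1}2\|w\|_{B_{r_0}}^2+\frac12\int_{D\setminus B_{r_0}}\Gamma|\nabla v|^2\le\Phi-E_*+C\frac{d^2}L\ls\frac{d^2}L .
\]
By the Poincar\'e inequality, $\bar w_{r_0}=q-p+O(d/\sqrt L)$. We know that $|q-p|\ge d$. Also $|\bar w_{r_0}|\ls\sqrt\ell\,\|w\|_{B_{r_0}}\ls d$ by \eqref{means}. This proves \eqref{r0}.

Now let $r=\gamma'm/\cT$, where the constant $\gamma'$ is so small that $2r\le r_0$. At good times $r\gtrsim L^{-1/2}$, and in the other case $r\gtrsim\nu/m$. So $\log(1/r)\ls L^{4/5}$. By \eqref{means} and \eqref{r0}, $|\bar w_r|\simeq d$.

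Rescale $B_{2r}$ to $B_2$, and mark the quantities of Section 3 for the rescaled map with a tilde. Then
\[
\tilde\nu=\nu/r,\quad \tilde\ell\simeq L,\quad \tilde\delta\ls r\cT\ls m,\quad \tilde\xi\ls m\sqrt L,\quad |\tilde c|\simeq d .
\]
Lemma \ref{low} gives $\nu/r\gtrsim mL^{-2/3}$, which is \eqref{claim}. In particular,
\begin{equation}\label{ellgood}
\ell=L+O(\log L)\qquad\text{at good times}.
\end{equation}

\textbf{Step 3. The dissipation.} Let $\mathcal R=\cD-\frac\vartheta2d^2/L$. Then
\[
|\mathcal R|\ls\cT^2+m^2\log L .
\]
At good times this follows from \eqref{short} and \eqref{ellgood}, and at the other times from \eqref{slow}. Since $|d'|\ls\cT$, there is $c_0>0$ such that
\[
\mathcal R'\le-\tfrac12\cT^2+Cm^2\le-c_0|\mathcal R|+Cm^2\log L .
\]
We integrate $\mathcal R'\le-c_0\mathcal R+Cm^2\log L$ forward in time. We integrate $\mathcal R'\le c_0\mathcal R+Cm^2\log L$ from $s$ to $\infty$. By \eqref{slow}, $m^2\log L$ varies more slowly than any exponential, so the two bounds give $|\mathcal R|\ls m^2\log L$. Consequently
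\begin{equation}\label{diss}
\int_s^{s+1}\cT^2\ls m^2\log L .
\end{equation}
In particular, every late interval of length one contains a good time.

\textbf{Step 4. The scale at all times.} Suppose that $\ell>L+L^{3/4}$ at a large time $s$, and put $\bar L=L(s)$. There is a good time in $[s,s+1]$. By \eqref{ellgood}, on some subinterval $\ell$ passes from $\bar L+\bar L^{3/4}$ to $\bar L+\frac12\bar L^{3/4}$ while staying between these values. On this subinterval, \eqref{par} and \eqref{claim} give
\[
|\ell'|\ls1+L^{2/3}\cT^2/m^2 .
\]
By \eqref{diss}, $\bar L^{3/4}\ls\bar L^{2/3}\log\bar L$, which is false. Therefore
\begin{equation}\label{ellall}
\ell=L+O(L^{3/4})\qquad\text{for all large }s .
\end{equation}

\textbf{Step 5. The equation for $d$.} Let $s$ be good, and let $V=c^\perp/|c^\perp|\in T_pN$. Let $\chi_1$ vanish for $|y-\alpha|\le\nu^{1/5}$, equal $1$ for $|y-\alpha|\ge\nu^{1/6}$, and be affine in $\log|y-\alpha|$ in between. We use \eqref{ss} with $\varphi=\chi_1\Pi(v)V$.

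Recall that $\nu+|\alpha|+\cT+\xi+\|v-p\|_\Gamma\ls d$. Therefore
\[
\int\Gamma v_s\cdot\varphi=2\vartheta\,q'\cdot V+O(d^{7/6}),\qquad \int\Gamma\chi_1|\nabla v|^2\ls d^{8/5}.
\]
On the support of $\nabla\chi_1$, Lemma \ref{neck} gives
\[
|\Gamma\Pi(v)V-\Pi(U)V|+|\Pi(U)V-V|\ls d^{1/3}.
\]
On the same set, $\|\nabla U\|_{L^2}\ls\nu^{4/5}$. Testing \eqref{force} with $\chi_1\Pi(U)V$ gives
\[
\int(\nabla\chi_1\cdot\nabla U)\cdot\Pi(U)V=O(\nu^{8/5}).
\]
We have $\int\nabla\chi_1\cdot\nabla\chi=\vartheta/\ell$ and $\|\nabla\chi_1\|_{L^2}\ls\ell^{-1/2}$. With \eqref{est}, it follows that
\[
\int\Gamma\nabla v\cdot\nabla\varphi=\int(\nabla\chi_1\cdot\nabla w)\cdot V+O(d^{17/15})=\frac{\vartheta|c^\perp|}\ell+O\Big(\frac{\cT}{\sqrt L}\Big).
\]
Thus $q'\cdot V=-d/(2\ell)+O(\cT/\sqrt L)$.

By \eqref{short}, $V$ differs from the unit vector $(q-\pi_S(q))/d$ by $O(\cT/d)$. So $d'=q'\cdot V+O(\cT^2/d)$. Using \eqref{ellgood} and $m\ls\cT$, we conclude that
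\begin{equation}\label{ode}
L'=\frac1{2L}+O\Big(\frac{\sqrt L\,\cT^2}{d^2}\Big).
\end{equation}
At times that are not good, \eqref{ode} follows directly from $|L'|\ls\cT/d$.

By \eqref{ode} and \eqref{diss},
\[
L(s+1)^2-L(s)^2=1+O(L^{-1/2}\log L).
\]
Summing gives first $L^2\sim s$, and then $L=\sqrt s+O(s^{1/4}\log s)$. Together with \eqref{ellall}, this proves \eqref{rate}.

\textbf{Step 6. The map at time $T$.} For small $r$ put $s_r=2\log(1/r)$ and
\[
f(r)=r^{-2}\int_{T-r^2}^T\int_{A_r}|\nabla u|^2 .
\]
The function $f$ is bounded. Fix a small $\kappa>0$. For $T-r^2\le t\le T-\kappa r^2/2$, estimate \eqref{basic} bounds the energy in $B_{2r}\setminus B_{r/4}$ by $C_\kappa\cT^2$. Choose $t'\in[T-\kappa r^2,T-\kappa r^2/2]$ at which $\cT^2\ls\cD(s_r)$. By \eqref{loc},
\begin{equation}\label{ann}
\sup_{t'\le t<T}\int_{A_r}|\nabla u|^2+\int_{t'}^T\!\!\int_{A_r}|u_t|^2\le C_\kappa\cD(s_r)+C\big(f(\tfrac r2)+f(r)+f(2r)\big).
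\end{equation}
Hence
\[
f(r)\le C_\kappa\cD(s_r)+C\kappa\big(f(\tfrac r2)+f(r)+f(2r)\big).
\]
By \eqref{slow}, $\cD(s_{2r})\simeq\cD(s_r)$. So for small $\kappa$, iteration gives $f(r)\ls\cD(s_r)$.

Let $s'$ correspond to $t'$. By \eqref{ann} and \eqref{basic},
\[
r^{-1}\|u(T)-q(s')\|_{L^2(A_r)}\ls\sqrt{\cD(s_r)}=o(d(s_r)).
\]
Since $|q(s')-q_\infty|\simeq d(s_r)$ and $L(s_r)\sim\sqrt{2|\log r|}$, this proves \eqref{body}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Modulating the parameters changes $\lambda$ by a factor $1+o(1)$. All points of $S$ are regular, so the assumptions of this section hold for large $s_0$, with $p_0=q_\infty$.

If $d>0$ and $\cD\le2C_3d^2/L$ at arbitrarily large times, then Proposition \ref{main} applies. Otherwise \eqref{key} gives $\cD\le2C_3\cT^2=-2C_3\cD'$ for all large $s$. Then $\cD$ decays exponentially, and so does $\nu$, by \eqref{par}.
\end{proof}

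\section{Construction of the solutions}

The following lemma keeps a solution close to the bubble, even when $\omega$ is unstable.

\begin{lemma}\label{trap}
Let $I=[t-\lambda(t)^2,t]\cap[0,t]$ and $r>0$, and let $\kappa$ be small. Suppose that on $I$ the solution is modulated, with $\|w\|_{B_r(a)}\le\epsilon_1$, $\lambda\le\epsilon_1r$ and
\[
E(u;B_r(a))\le E_*+\kappa^2,\qquad \frac{\lambda^2}{r^2}\log\frac r\lambda\le\kappa^2,\qquad \int_I\|u_t\|_{L^2}^2\le\kappa^2 .
\]
If $0\in I$, suppose also that $\|w(0)\|_{B_r(a(0))}\le\kappa$. Then $\|w(t)\|_{B_r(a(t))}\ls\kappa$.
\end{lemma}

\begin{proof}
By \eqref{mod}, on $I$ the parameters $a$ and $\lambda$ vary by $O(\kappa\lambda(t))$, and $R$ varies by $O(\kappa)$. If $0\in I$, let $t'=0$. Otherwise choose $t'\in I$ with $\lambda(t)\|u_t(t')\|_{L^2}\le\kappa$. In both cases $\|w(t')\|_{B_r(a(t'))}\ls\kappa$, by hypothesis or by Lemma \ref{coer} with the second choice of $\mathcal X$.

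We also have $\|u(t)-u(t')\|_{L^2}\le\kappa\lambda(t)$. Hence $\lambda^{-1}\|w\|_{L^2(B_{R_0\lambda}(a))}\ls\kappa$ at time $t$. Now apply Lemma \ref{coer} with the first choice of $\mathcal X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
We divide the proof into six steps.

\textbf{Step 1. The initial data.} After a rotation of $\hat D$, we may assume that $p_0=\omega(\infty)$ is a regular point of $S$. Since $\dim N>\dim M_0$, there is a unit vector $V_0\in T_{p_0}N$ orthogonal to $S$.

Fix a smooth map $\mathrm{Ex}(x,V)=x+V+O(|V|^2)$, defined for $x\in\R^n$ and small $V$, that agrees with the exponential map of $N$ on $TN$. For small $d_0>0$ put
\[
L_0=\log(1/d_0),\qquad \varepsilon=d_0/\sqrt{L_0},\qquad p_1=\mathrm{Ex}(p_0,d_0V_0).
\]
Then $\dist(p_1,S)=d_0+O(d_0^2)$.

Choose smooth tangent fields $\tilde Y_j$ along $\omega$, with compact support in $D$, that are close to $Y_j$ in $H^1(\hat D)$. Let $\chi_0$ be a smooth cut-off that vanishes for $|z|\le1$, equals $1$ for $|z|\ge d_0^{-1/2}$, and satisfies $|\nabla\chi_0|\ls1/(L_0|z|)$. For $\zeta\in\R^k$ with $|\zeta|\le\Lambda_0\varepsilon$, put
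\[
\omega_\zeta=\mathrm{Ex}\Big(\omega,\ \sum_j\zeta_j\tilde Y_j+d_0\chi_0\Pi(\omega)V_0\Big).
\]
The last field has $H^1(\hat D)$ norm $O(\varepsilon)$. So for small $d_0$,
\[
E(\omega_\zeta)\le E_*-c_0|\zeta|^2+C\varepsilon^2,
\]
where $c_0>0$ and $C$ do not depend on $\Lambda_0$.

Take a conformal chart $B_4$ centred at a point of the given open set. Let $u_0^\zeta=\omega_\zeta(\cdot/\lambda_0)$ on $B_2$, and $u_0^\zeta=p_1$ outside $B_3$. On $B_3\setminus B_2$ we interpolate, using the chart $\mathrm{Ex}(p_1,\cdot)$. This gives an admissible map, at an energy cost $O(\lambda_0^2)$.

We fix $\Lambda_0$ large, then take $d_0$ small, and choose $\lambda_0$ last. Every $u_0=u_0^\zeta$ satisfies
\begin{equation}\label{data}
\begin{gathered}
\|u_0-\omega(\cdot/\lambda_0)\|_{B_2}<C_4\varepsilon,\qquad E(u_0)<E_*+C_4\varepsilon^2,\qquad \sup|u_0|<C_4,\\
\sup_{\lambda_0/\varepsilon\le r\le2}\fint_{B_r}|u_0-p_1|<C_4\varepsilon,
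\end{gathered}
\end{equation}
with $C_4$ independent of $d_0$ and $\lambda_0$. These conditions are open in $C^1$.

To first order, modulating $u_0^\zeta$ changes $w$ by a Jacobi field, and Jacobi fields are orthogonal to the $Y_j$. Hence, for large $\Lambda_0$,
\begin{equation}\label{bdry}
E(u_0^\zeta)<E_*-\varepsilon^2\quad\text{and}\quad|b-\zeta|<|\zeta|\qquad\text{when }|\zeta|=\Lambda_0\varepsilon .
\end{equation}
Here and below, $b$ is computed on $B_1(a)$.

\textbf{Step 2. Trapping.} Let $u_0$ be any smooth admissible map that satisfies \eqref{data}. Put $t_2=\Lambda\lambda_0^2$, where $\Lambda$ will be chosen in terms of $d_0$. Let $t^*$ be the supremum of the times $t\le t_2$ such that the solution exists on $[0,t]$ and satisfies $E(u)>E_*-\varepsilon^2$ there. If there is no such time, set $t^*=0$. Then
\begin{equation}\label{smalldiss}
\int_0^{t^*}\|u_t\|_{L^2}^2\,dt\ls\varepsilon^2 .
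\end{equation}
As long as the solution stays modulated, \eqref{mod} gives $|a|+\lambda\ls\lambda_0\sqrt\Lambda$. For small $\lambda_0$ we therefore have $\lambda^2|\log\lambda|\ll\varepsilon^2$. Lemma \ref{trap} with $r=1$ and a continuity argument show that the solution stays modulated on $[0,t^*)$, with
\begin{equation}\label{tube}
\|w\|_{B_1(a)}\ls\varepsilon,\qquad E(u;M\setminus B_1(a))\ls\varepsilon^2 .
\end{equation}
The second bound follows from the first and \eqref{expand}.

\textbf{Step 3. We have $t^*<t_2$ if $\Lambda$ is large.} Suppose that $t^*=t_2$, and put $g(t)=\int_0^t\|u_t\|_{L^2}$. By Hardy's inequality and \eqref{smalldiss},
\[
\int_0^{t_2}\big(\|u_t\|_{L^2}^2+g^2/t^2\big)dt\ls\varepsilon^2 .
\]
So there is $t\in(\sqrt\Lambda\lambda_0^2,t_2)$ with $t\|u_t\|_{L^2}^2+g^2/t\ls\varepsilon^2/\log\Lambda$.

Fix a large integer $J$. Let $o(1)$ denote quantities that tend to zero as $\Lambda\to\infty$ with $J$ and $d_0$ fixed. By \eqref{tube}, there is $r\in[2^{-J}\sqrt t,\sqrt t]$ such that
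\[
\|\nabla w\|^2_{L^2(B_{2r}(a)\setminus B_{r/2}(a))}\ls\varepsilon^2/J .
\]
Rescale $B_{2r}(a)$ to $B_2$. By \eqref{mod}, $\nu+|a|/r\ls(\lambda_0+g)/r=o(1)$. Also $\delta=o(1)$. So \eqref{size} gives $\xi\ls\varepsilon/\sqrt J$ for large $\Lambda$.

By Lemma \ref{neck}, the mean of $u(t)$ over $A_r(a)$ is at distance at most
\[
Cd_0\sqrt{(1+\log J)/J}+o(1)
\]
from $S$. On the other hand, $\|u(t)-u_0\|_{L^2}\le g$, so by \eqref{data} this mean equals $p_1+O(\varepsilon)+o(1)$. Choose $J$ large, then $d_0$ small, then $\Lambda$ large. We obtain $\dist(p_1,S)<d_0/2$, a contradiction.

\textbf{Step 4. Choice of $\zeta$.} By Step 3, either the solution blows up at time $t^*$, or it exists beyond $t^*$ and $E(u(t^*))\le E_*-\varepsilon^2$.

In the second case, Lemma \ref{coer} with the third choice of $\mathcal X$ shows that $b(t^*)\ne0$. With the second choice of $\mathcal X$, it shows that $u_t\ne0$ just after $t^*$. So the energy is strictly decreasing there.

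If $k=0$, then $b=0$ and the second case cannot occur. Every $u_0$ that satisfies \eqref{data} then blows up at time $t^*$.

Let $k\ge1$, and suppose that the second case occurs for every $\zeta$. By (F1) and the strict decrease of the energy, $t^*$ is a continuous function of $\zeta$. So $\zeta\mapsto b(t^*(\zeta))$ is a continuous map from the closed ball $|\zeta|\le\Lambda_0\varepsilon$ to $\R^k\setminus\{0\}$. On the boundary sphere we have $t^*=0$, and the map has degree one by \eqref{bdry}. This is impossible. Hence some $u_0^\zeta$ blows up at time $t^*$.

\textbf{Step 5. The rate.} Consider a solution that blows up at $T=t^*\le t_2$. By \eqref{mod} and \eqref{smalldiss}, $a(t)$ and $\lambda(t)$ converge as $t\to T$. By \eqref{tube} and (F1), the limit of $\lambda$ is zero, and $x_*=\lim a(t)$ is the only singular point. For small $\lambda_0$ it lies in the given open set. Moreover,
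\[
\lambda(t)+|a(t)-x_*|\ls\varepsilon\sqrt{T-t}\qquad(0\le t<T).
\]
So \eqref{hyp} holds with $s_0=-\log T$, provided that $d_0$ and $\lambda_0$ are small.

Since $\Phi(s_0)\le E(u_0)$, Lemma \ref{en} gives $\cD(s_0)\ls\varepsilon^2+T^{1/4}\ls\varepsilon^2$. At $t=0$, the last display gives $\sqrt T\gtrsim\lambda_0/\varepsilon$ and $|x_*|\ls\varepsilon\sqrt T$. So the last condition in \eqref{data} yields $q(s_0)=p_1+O(\varepsilon)$.

It follows that $d(s_0)\simeq d_0$ and that $\cD\le Cd^2/L$ at $s_0$, with $C$ independent of $d_0$. For small $d_0$, Proposition \ref{main} gives \eqref{rate} and \eqref{body}.

\textbf{Step 6. The profile.} By \eqref{par}, $\lambda+|a-x_*|=o(\sqrt{T-t})$. Fix a small $r_0>0$. Since $\Phi\to E_*$, we have $E(v;B_{r_0}(\alpha))\le E_*+Cr_0^2$ for large $s$. Lemma \ref{trap} with $r=r_0\sqrt{T-t}$ then gives
\[
\limsup_{s\to\infty}\|w\|_{B_{r_0}(\alpha)}\ls r_0 .
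\]
By \eqref{expand} and $\Phi\to E_*$, also
\[
\limsup_{s\to\infty}\int_{D\setminus B_{r_0}(\alpha)}\Gamma|\nabla v|^2\ls r_0^2 .
\]
Since $r_0$ is arbitrary, the singularity is modelled on $\omega$.

Finally, let $\phi$ vanish on $B_{\sqrt{T-t}}(x_*)$ and equal $1$ outside $B_{2\sqrt{T-t}}(x_*)$. Integrating \eqref{loc} from $t$ to $T$ gives $\frac12\int\phi^2|\nabla u(t)|^2=E(u(T))+o(1)$. The remaining part of the energy tends to $E_*$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
By White's theorem \cite{Wh}, for a generic metric no closed immersed minimal submanifold has a nonzero Jacobi field for the area. Let $\omega$ parametrize an immersed minimal sphere conformally, and let $Z$ be a Jacobi field for the energy. The linearized Hopf differential of $Z$ is holomorphic on $\mathbb S^2$, hence zero. Therefore the normal part of $Z$ is a Jacobi field for the area, and so it vanishes. Then $Z=d\omega(X)$ for a conformal vector field $X$; see also \cite{EM}. Thus $\omega$ is nondegenerate, and (1) follows from Theorem \ref{t1}.

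For (2), let $\omega$ have least energy among all homotopically nontrivial maps $\mathbb S^2\to N$ \cite{SU,MY}. It has index zero, so it is enough to show that it is an immersion. If $\dim N=3$, this is a theorem of Meeks and Yau \cite{MY}.

Let $\dim N\ge4$. By minimality, $\omega$ is not a multiple cover of another sphere. It does not factor through a map $\R P^2\to N$ either. Indeed, such a map is trivial on $\pi_1$, so up to homotopy it factors through the collapse $\R P^2\to\mathbb S^2$, and then $\omega$ would be null-homotopic. Hence $\omega$ is prime. By Moore's theorem \cite{Mo}, for a generic metric prime minimal spheres have no branch points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
In (1) and (2), after scaling, $N$ is a surface of revolution that is given near the unit circle by $(x_1^2+x_2^2)^{1/2}=1-\frac\kappa2x_3^2+O(x_3^4)$. For the torus we use the inner equator, where $\kappa<0$. The flat unit disc $\mathbb D$ is a bubble.

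Its form $Q$ splits into two parts. The first is the form for the target $\mathbb S^1$, which is nonnegative and has only the M\"obius kernel \cite{SWZ0}. The second is
\[
\int_{\mathbb D}|\nabla f|^2-\kappa\int_{\partial\mathbb D}f^2 .
\]
The Steklov eigenvalues of $\mathbb D$ are $0,1,2,\dots$. So the bubble is nondegenerate when $\kappa\notin\{0,1,2,\dots\}$, and it has index zero when $\kappa<0$.

In (3), take $\omega=(\mathrm{id},0)$. Then $Q$ is the sum of the form for the identity of $\mathbb S^2$ and the positive form $\int_{\mathbb S^2}|\nabla f|^2+f^2$. So $\omega$ is nondegenerate and has index zero.
\end{proof}

\end{document}
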